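\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[left=2cm,right=2cm,bottom=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Assumption}[Theorem]{Assumption}
\newtheorem{Notation}[Theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\Four}{\mathfrak{F}}
\newcommand{\HS}{\operatorname{HS}}
\newcommand{\df}{\mathrm{d}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\norm}[1]{\Vert #1\Vert}

\title[Uniqueness and stability for the stochastic NLS]{Uniqueness and the optimal range of stability for the stochastic nonlinear Schr\"odinger equation on compact manifolds}
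\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove pathwise uniqueness and Lipschitz stability in $L^2$ for the nonlinear Schr\"odinger equation with multiplicative noise on all compact 3D manifolds for powers $\alpha\le3$, and on all compact 4D manifolds for $\alpha\le2$. The noise need not be linear, conservative or regular in space. For every other energy-subcritical power in dimension $d\ge3$, the stability estimate fails on some smooth compact manifold, even without noise. On the same manifold, the loss of derivatives in the Strichartz estimates of Burq, G\'erard and Tzvetkov is optimal for all admissible exponents.
\end{abstract}

\maketitle

\section{Introduction and main results}

We study the It\^o equation
\begin{equation}\label{SNLS}
\df u=\big(\im\Delta u-\im\lambda|u|^{\alpha-1}u+\mu(u)\big)\df t-\im B(u)\,\df W,\qquad t\in(0,T),
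\end{equation}
on a compact riemannian manifold $M$ of dimension $d$, always smooth and without boundary. Here $\Delta$ is the Laplace-Beltrami operator, $\alpha>1$, $\lambda\in\{-1,1\}$, and $W$ is a cylindrical Wiener process. The basic example is the Stratonovich noise $-\im\sum_m e_mu\circ\df\beta_m$ with independent Brownian motions $\beta_m$, for which $\mu(u)=-\frac12\sum_me_m^2u$.

Brze\'zniak, Hornung and Weis, \cite{BHW}, proved pathwise uniqueness in $H^1(M)$ for $d=3$, $\alpha\le3$ and real $e_m$ with $\sum_m(\norm{e_m}_{L^\infty}+\norm{\nabla e_m}_{L^3})^2<\infty$. This extended a deterministic theorem of Burq, G\'erard and Tzvetkov, \cite{BGT}. They left the case $d\ge4$ open. Our first result includes dimension four, lowers the regularity of the solutions and adds a stability estimate. It only requires $\mu$ and $B$ to be Lipschitz on bounded subsets of $L^2(M)$. In the example, complex $e_m$ with $\sum_m|e_m|^2\in L^\infty(M)$ are allowed.

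\begin{Theorem}\label{Uniqueness}
Let $M$ be a compact riemannian manifold. Let $d=3$ and $\alpha\in(1,3]$, or $d=4$ and $\alpha\in(1,2]$, and set
\[
s:=\max\Big\{\frac d4,\frac{d(\alpha-1)}{2\alpha}\Big\}\le1.
\]
Under Assumption \ref{Noise}, $H^s$-solutions of \eqref{SNLS} are pathwise unique. Moreover, for all $R,T,\varepsilon>0$ there is $K$ such that any two $H^s$-solutions driven by the same $W$ satisfy
\begin{equation}\label{Stab}
\Prob\Big(\sup_{t\le T}\norm{u_1(t)-u_2(t)}_{L^2}>K\norm{u_1(0)-u_2(0)}_{L^2},\ \max_{j=1,2}\sup_{t\le T}\norm{u_j(t)}_{H^s}\le R\Big)\le\varepsilon.
\end{equation}
\end{Theorem}

For $d=3$ we have $s<1$ whenever $\alpha<3$. For $d=4$, we can combine the theorem with the martingale solutions of \cite{BHWex}, Corollary 1.2, and the Yamada-Watanabe theorem of \cite{Kunze}, Theorem 5.3 and Corollary 5.4, as is done in \cite{BHW} for $d=3$.

\begin{Corollary}
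Let $d=4$, and let $\lambda=1$, $\alpha\in(1,2]$ or $\lambda=-1$, $\alpha\in(1,2)$. Take Stratonovich noise with real $e_m$ and $\sum_m(\norm{e_m}_{L^\infty}+\norm{\nabla e_m}_{L^4})^2<\infty$. Then \eqref{SNLS} has a unique global strong solution for each initial value in $H^1(M)$, and uniqueness in law holds.
\end{Corollary}

Defocusing martingale solutions exist for all $d\ge3$ and $\alpha<1+\frac4{d-2}$, so one would like Theorem \ref{Uniqueness} to hold with $s=1$ in this whole range. This is false. Without noise, \eqref{SNLS} becomes
\begin{equation}\label{NLS}
\im\partial_tu+\Delta u=\lambda|u|^{\alpha-1}u.
\end{equation}
We call \eqref{NLS} \emph{stable on $M$} if there are some $R,T_0,K>0$ such that all $H^1$-solutions with $\sup_{t\le T_0}\norm{u_j(t)}_{H^1}\le R$ satisfy
\[
\sup_{t\le T_0}\norm{u_1(t)-u_2(t)}_{L^2}\le K\norm{u_1(0)-u_2(0)}_{L^2}.
\]

\begin{Theorem}\label{Sharp}
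Let $d\ge3$, $\lambda\in\{-1,1\}$ and $1<\alpha<1+\frac4{d-2}$. Then \eqref{NLS} is stable on every compact $d$-dimensional manifold if and only if $d=3$ and $\alpha\le3$, or $d=4$ and $\alpha\le2$.
\end{Theorem}

In each dimension, one manifold serves for all excluded powers. We stress that we do not construct two solutions with the same initial value. Uniqueness without stability, for instance for $d=3$ and $3<\alpha<5$, is not decided here.

The counterexample comes from a linear result. By \cite{BGT}, the estimate
\begin{equation}\label{Loss}
\norm{e^{\im t\Delta}f}_{L^q(0,1;L^p(M))}\lesssim\norm f_{H^\sigma(M)}
\end{equation}
holds with $\sigma=\frac1q$ if $(q,p)$ is \emph{admissible}, i.e. $p,q\ge2$, $p<\infty$ and $\frac2q+\frac dp=\frac d2$. Spheres show that this loss is needed for $q=2$. For $q>2$, its optimality appears to have been open; see \cite{BSS}. The loss is smaller on tori and Zoll manifolds, see \cite{BGT} and \cite{HSZoll}, and there is a logarithmic gain in nonpositive curvature, \cite{HS}.

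\begin{Theorem}\label{Linear}
For each $d\ge2$ there is a compact $d$-dimensional manifold on which \eqref{Loss} fails for every admissible pair and every $\sigma\in[0,\frac1q)$.
\end{Theorem}

Let us mention related work. The stochastic equation was treated on surfaces in \cite{BM} and \cite{BHWex}, and on tori in \cite{CM}. Special geometries allow larger ranges in the deterministic case. We refer to \cite{BGT3} for subquintic equations on $S^3$ and $S^2\times S^1$, to \cite{KK} for critical well-posedness on tori, and to \cite{LZ} for unconditional uniqueness of the cubic equation in $H^{1/2}(\mathbb T^3)$. In dimension four, G\'erard and Pierfelice, \cite{GP}, handled Hartree nonlinearities on general manifolds and quadratic ones for zonal data on $S^4$. An instability in $H^1(S^6)$ was found in \cite{BGTinst}.

We now describe the proofs. Unlike \cite{BGT} and \cite{BHW}, we do not use Yudovich's argument. The nonlinearity changes the mass of $w=u_1-u_2$ only through a term $\int_M\overline Vw^2$, and $w^2$ oscillates in time. We remove this term by a correction to the mass built from the heat semigroup. It requires only H\"older continuity of $V$ in time. Modified energies on manifolds were used in \cite{PTV}, and time regularity of non-algebraic potentials was exploited in \cite{KK}.

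For Theorem \ref{Linear}, we construct $N^{1-o(1)}$ quasimodes of frequency about $N$ which focus at one point and have eigenvalues in $N\Z$. Their superposition refocuses with period $2\pi/N$. The waves repeatedly pass a hyperbolic closed geodesic, which acts on their amplitudes as a Fourier transform. A small perturbation of the metric uses this to read the digits of the frequency and to adjust the length of the path accordingly. The ingredients have precedents in quasimodes along closed geodesics, \cite{Ralston}, return maps near homoclinic tangencies, \cite{GTS}, and phase estimation, \cite{Kitaev}. Finally, we show that stability forces the nonlinear flow to rotate certain Strichartz maximizers at a speed depending on their amplitude. This gives a contradiction by phase decoherence, the mechanism of \cite{BGTinst}.

Section 2 contains definitions and known estimates. Theorems \ref{Uniqueness}, \ref{Linear} and \ref{Sharp} are proved in Sections 3, 4 and 5, respectively.

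\section{Definitions and auxiliary results}

We write $a:=\alpha-1$, $F(z):=|z|^az$ and $\norm\cdot_p:=\norm\cdot_{L^p}$. The symbol $\lesssim$ denotes an inequality up to a constant. Notation introduced in one of the Sections 3--5 is local to that section.

\begin{Assumption}\label{Noise}
$W$ is a cylindrical Wiener process on a separable real Hilbert space $\mathcal Y$, relative to a filtration $(\mathcal F_t)$ satisfying the usual conditions. The maps $\mu:L^2(M)\to L^2(M)$ and $B:L^2(M)\to\HS(\mathcal Y,L^2(M))$ are Lipschitz on bounded sets.
\end{Assumption}

For a Hilbert-Schmidt operator $\Gamma$, we denote by $\Gamma_l$ its values on a fixed orthonormal basis of $\mathcal Y$.

\begin{Definition}
An \emph{$H^s$-solution} is an adapted process with deterministic initial value and weakly continuous paths in $H^s(M)$ which satisfies the integrated form of \eqref{SNLS} in $H^{-2}(M)$. \emph{Pathwise uniqueness} means that two such solutions with the same $W$ and the same initial value are indistinguishable.
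\end{Definition}

In Theorem \ref{Uniqueness} we have $H^s\hookrightarrow L^{2\alpha}$. Hence $F(u)\in L^\infty(0,T;L^2)$ almost surely, so $u$ satisfies Duhamel's formula in $L^2$ and is continuous in $L^2$.

Let $1=\sum_{N=1,2,4,\dots}P_N$ be a smooth dyadic decomposition with respect to $\sqrt{-\Delta}$. The following facts come from the semiclassical functional calculus, see \cite{BGT}, Proposition 2.1 and Corollary 2.2.

\begin{Lemma}\label{Bernstein}
Let $1\le p\le q\le\infty$ and $N\ge1$. Uniformly for $\varphi$ in bounded subsets of $C_c^\infty(\R)$,
\[
\norm{\varphi(N^{-2}\Delta)f}_q+N^{-1}\norm{\nabla\varphi(N^{-2}\Delta)f}_q\lesssim N^{\frac dp-\frac dq}\norm f_p.
\]
If $\varphi$ vanishes near $0$, then also $\norm{\varphi(N^{-2}\Delta)f}_p\lesssim_\varphi N^{-1}\norm{\nabla f}_p$.
\end{Lemma}

\begin{Lemma}[\cite{BGT}, Proposition 2.9]\label{Strichartz}
For admissible $(q,p)$, $\varphi\in C_c^\infty(\R)$ and $N\ge1$,
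\[
\norm{e^{\im t\Delta}\varphi(N^{-2}\Delta)f}_{L^q(0,1/N;L^p)}\lesssim\norm f_2.
\]
\end{Lemma}

For $2\le r<\infty$, the space $L^r$ has martingale type 2, so that (see \cite{Brz})
\begin{equation}\label{Type}
\E\Big\Vert\int_I\Gamma\,\df W\Big\Vert_r^2\lesssim\E\int_I\sum_l\norm{\Gamma_l}_r^2\,\df t.
\end{equation}
We also use the Christ-Kiselev lemma, \cite{CK}: an integral operator which is bounded from $L^{p'}_t$ to $L^p_t$, with values in Banach spaces and $p>2$, remains bounded with comparable norm when its kernel is restricted to $t'<t$.

\section{Uniqueness}

In the situation of Theorem \ref{Uniqueness}, we set
\[
b:=\min\{a,1\},\quad\beta:=bs\le1,\quad k:=\max\{4,2\alpha\},\quad\frac1r:=\frac12-\frac ak,\quad\frac1m:=\frac{2a}k.
\]
Distinguishing $a\le1$ and $a>1$, one checks that
\begin{equation}\label{Exponents}
H^s\hookrightarrow L^k,\qquad\frac d2-\frac dr=\beta,\qquad\frac1m=1-\frac2r=\frac b2+\frac{a-b}k.
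\end{equation}
In particular, $H^\beta\hookrightarrow L^r$ and $(2/\beta,r)$ is admissible.

Let $u_1,u_2$ be solutions with $\norm{u_j(0)}_{H^s}\le R$. Let $\rho_1$ be the first time at which one of their $H^s$-norms exceeds $R$. All stopping times are capped at $T$. The martingales
\[
\mathcal M_j(t):=\int_0^{t\wedge\rho_1}e^{-\im t'\Delta}B(u_j)\,\df W,\qquad\mathcal M_j(t):=0\text{ for }t<0,
\]
have bounded integrands. Let $\rho_2$ be the first time $t$ at which one of their seminorms in $C^{1/2-\beta/4}([0,t],L^2)$ exceeds $L$. By Kolmogorov's criterion, we can choose $L$, independently of the solutions, with $\Prob(\rho_2<T)\le\varepsilon/2$. We fix a stopping time $\rho\le\rho_1\wedge\rho_2$. Constants may depend on $R,T,L$, but not on $\rho$ or the solutions.

On $[0,\rho]$ we set $w:=u_1-u_2$. Then $F(u_1)-F(u_2)=Uw+V\overline w$, where
\[
U:=\frac{\alpha+1}2\int_0^1|u_2+\theta w|^a\df\theta,\qquad V:=\frac a2\int_0^1|u_2+\theta w|^{a-2}(u_2+\theta w)^2\df\theta.
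\]
The function $U$ is real, and $U,V$ are bounded in $L^{k/a}$. We extend $w$ to $t<0$ and $t>\rho$ by the free Schr\"odinger flow. Then
\begin{equation}\label{Diff}
\df w=(\im\Delta w+f)\,\df t+\Gamma\,\df W,\qquad\norm f_{H^{-\beta}}+\norm\Gamma_{\HS}\lesssim\norm w_2,
\end{equation}
where $f$ and $\Gamma$ vanish outside $[0,\rho]$. The bound on $f$ follows from $\frac1{r'}=\frac12+\frac ak$ and $L^{r'}\hookrightarrow H^{-\beta}$. We abbreviate
\[
y(t):=\E\norm{w(t)}_2^2,\qquad\mathcal I(t):=\int_{-2}^ty(t')\,\df t'=2y(0)+\int_0^ty(t')\,\df t'.
\]
For $t<0$ we put $V(t):=V(0)$ and $\mathcal F_t:=\mathcal F_0$. For $\tau\in(0,1]$, let
\[
V_\tau(t):=\frac1\tau\int_{t-\tau}^t\overline{V(t')}\,\df t',\qquad Z_\tau(t):=1+\tau^{-\frac12}\sum_{j=1,2}\sup_{t-\tau\le t'\le t}\norm{\mathcal M_j(t)-\mathcal M_j(t')}_2.
\]

\begin{Lemma}\label{TimeReg}
We have $\E[Z_\tau(t)\,|\,\mathcal F_{t-\tau}]\lesssim1$. For $t\le\rho$, we have $Z_\tau(t)\lesssim\tau^{-\beta/4}$ and
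\[
\norm{\partial_tV_\tau(t)}_m+\norm{\partial_\tau V_\tau(t)}_m\lesssim\tau^{\frac\beta2-1}Z_\tau(t).
\]
\end{Lemma}

\begin{proof}
The bounds on $Z_\tau$ follow from Doob's inequality and the definition of $\rho_2$. Let $0\le t'\le t\le\rho$ and $t-t'\le\tau$. Duhamel's formula gives $\norm{u_j(t)-u_j(t')}_2\lesssim\tau^{s/2}Z_\tau(t)$. Since
\[
\big||z|^{a-2}z^2-|\zeta|^{a-2}\zeta^2\big|\lesssim(|z|+|\zeta|)^{a-b}|z-\zeta|^b,
\]
H\"older's inequality and \eqref{Exponents} yield $\norm{V(t)-V(t')}_m\lesssim\tau^{\beta/2}Z_\tau(t)$. It remains to note that $\tau\partial_tV_\tau(t)=\overline{V(t)}-\overline{V(t-\tau)}$ and $\tau\partial_\tau V_\tau(t)=\overline{V(t-\tau)}-V_\tau(t)$.
\end{proof}

The next estimate shows that the Strichartz estimates compensate exactly for this singularity in $\tau$.

\begin{Prop}\label{Key}
With $w_\tau:=e^{\tau\Delta}w$, we have
\[
\E\int_0^{t\wedge\rho}\int_0^1\tau^{\frac\beta2-1}Z_\tau(t')\norm{w_\tau(t')}_r^2\,\df\tau\,\df t'\lesssim\mathcal I(t),\qquad t\in[0,T].
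\]
\end{Prop}

\begin{proof}
\emph{Step 1.} Lemma \ref{Strichartz} and H\"older's inequality give
\[
\int_0^{1/N}\norm{e^{\im\theta\Delta}P_N\phi}_r^2\,\df\theta\lesssim N^{\beta-1}\norm{P_N\phi}_2^2.
\]
We write Duhamel's formula on $[t'-\theta,t']$, use \eqref{Type} and average over $\theta\in[0,1/N]$. This bounds $\E\norm{P_Nw(t')}_r^2$ by a multiple of
\[
\E\int_0^{1/N}\Big(N\norm{e^{\im\theta\Delta}P_Nw}_r^2+N^{-1}\norm{e^{\im\theta\Delta}P_Nf}_r^2+\sum_l\norm{e^{\im\theta\Delta}P_N\Gamma_l}_r^2\Big)\df\theta,
\]
where $w,f,\Gamma$ are evaluated at $t'-\theta$. Integrating in $t'$ and summing over $N$, we get from \eqref{Diff}
\begin{equation}\label{Besov}
\E\int_{-1}^t\sum_NN^{-\beta}\norm{P_Nw}_r^2\,\df t'\lesssim\E\int_{-2}^t\big(\norm w_2^2+\norm f_{H^{-1}}^2+\norm\Gamma_{\HS}^2\big)\df t'\lesssim\mathcal I(t).
\end{equation}

\emph{Step 2.} We split $w_\tau(t')=e^{(1+\im)\tau\Delta}w(t'-\tau)+D_\tau(t')$. The first term is $\mathcal F_{t'-\tau}$-measurable. In its contribution we drop the restriction $t'\le\rho$ and then remove $Z_\tau$ by conditioning. Lemma \ref{Bernstein} gives $\norm{e^{(1+\im)\tau\Delta}P_N\phi}_r\lesssim(1+\tau N^2)^{-1}\norm{P_N\phi}_r$. Schur's test with the kernel $(\tau N^2)^{\beta/4}(1+\tau N^2)^{-1}$ therefore yields
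\[
\int_0^1\tau^{\frac\beta2-1}\norm{e^{(1+\im)\tau\Delta}\phi}_r^2\,\df\tau\lesssim\sum_NN^{-\beta}\norm{P_N\phi}_r^2.
\]
After a shift in $t'$, this contribution is controlled by \eqref{Besov}.

The term $D_\tau(t')$ is $e^{\tau\Delta}$ applied to the Duhamel integrals over $[t'-\tau,t']$. By \eqref{Diff} and the smoothing of the heat semigroup,
\[
\E\norm{D_\tau(t')}_{H^\beta}^2\lesssim(\tau^{1-2\beta}+\tau^{-\beta})\int_{t'-\tau}^{t'}y\lesssim\frac1\tau\int_{t'-\tau}^{t'}y.
\]
Using $Z_\tau\lesssim\tau^{-\beta/4}$, we bound its contribution by a multiple of $\mathcal I(t)\int_0^1\tau^{\beta/4-1}\df\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Uniqueness}]
\emph{Step 1.} We apply It\^o's formula to the squared norm of the $L^2$-valued It\^o process $e^{-\im t\Delta}w$. Since $U$ is real,
\begin{equation}\label{Mass}
y(t)\le C\mathcal I(t)+2\Big|\E\int_0^{t\wedge\rho}\int_M\overline Vw^2\,\df x\,\df t'\Big|.
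\end{equation}
For $t\le\rho$ we define the correction
\[
\mathcal Q(t):=\int_0^{\tau_0}\int_MV_\tau(t)w_\tau(t)^2\,\df x\,\df\tau.
\]
H\"older's inequality gives
\begin{equation}\label{Tri}
\Big|\int_MV_\tau\phi\psi\,\df x\Big|\lesssim\norm\phi_r\norm\psi_2\lesssim\norm\phi_{H^1}\norm\psi_2.
\end{equation}
Hence $|\mathcal Q|\lesssim\sqrt{\tau_0}\norm w_2^2$, and we fix $\tau_0\in(0,1]$ such that $|\mathcal Q|\le\frac14\norm w_2^2$.

\emph{Step 2.} We have $\df w_\tau=\im\partial_\tau w_\tau\,\df t+e^{\tau\Delta}(f\,\df t+\Gamma\,\df W)$. It\^o's formula and an integration by parts in $\tau$ show that $\mathcal Q$ has the drift
\begin{align*}
&-\im\int_M\overline Vw^2+\im\int_MV_{\tau_0}w_{\tau_0}^2+\int_0^{\tau_0}\int_M(\partial_tV_\tau-\im\partial_\tau V_\tau)w_\tau^2\\
&\qquad+\int_0^{\tau_0}\int_MV_\tau\Big(2w_\tau e^{\tau\Delta}f+\sum_l(e^{\tau\Delta}\Gamma_l)^2\Big).
\end{align*}
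To be precise, we first integrate over $[\tau_1,\tau_0]$, take expectations and let $\tau_1\to0$. The boundary term converges boundedly, because $V$ is continuous in $L^m$ and $w$ is bounded in $L^r$. The other terms converge by the following bounds.

By \eqref{Tri} and \eqref{Diff}, the second and fourth terms are $O(\norm w_2^2)$. Here we use
\[
\int_0^1\norm{e^{\tau\Delta}\phi}_{H^{j+1}}^2\,\df\tau\lesssim\norm\phi_{H^j}^2,\qquad j=-1,0.
\]
The third term is controlled by Lemma \ref{TimeReg} and Proposition \ref{Key}, since $\frac1m+\frac2r=1$. Thus
\[
\Big|\E\int_0^{t\wedge\rho}\int_M\overline Vw^2\,\df x\,\df t'\Big|\le\tfrac14y(t)+C\mathcal I(t).
\]
With \eqref{Mass} and Gronwall's lemma, we conclude that $y(T)\le Cy(0)$.

\emph{Step 3.} Let $\eta>0$, and let $\rho$ be the minimum of $\rho_1$, $\rho_2$ and the first time at which $\norm{u_1-u_2}_2$ exceeds $\eta$. Chebyshev's inequality gives
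\[
\Prob\Big(\sup_{t\le T}\norm{u_1-u_2}_2>\eta,\ \rho_1=T\Big)\le\frac\varepsilon2+\frac{Cy(0)}{\eta^2}.
\]
We obtain \eqref{Stab} by taking $\eta=K\sqrt{y(0)}$, or by letting $\eta\to0$ if $y(0)=0$. Weakly continuous paths are bounded, so uniqueness follows as $\varepsilon\to0$ and $R\to\infty$.
\end{proof}

\section{Optimality of the Strichartz estimates}

Theorem \ref{Linear} is an immediate consequence of the following result, since its functions have $H^\sigma$-norms $O(N_\ell^\sigma)$ for $\sigma\in[0,1]$.

\begin{Prop}\label{Lower}
Let $d\ge2$. There are a compact manifold $M$, numbers $N_\ell\to\infty$ and smooth functions $f_\ell,\tilde f_\ell$, $\ell\ge10$, each satisfying $\norm f_2^2+N_\ell^{-2}\norm{\nabla f}_2^2\le1$, such that for all $p,q\in[2,\infty]$
\[
\norm{e^{\im t\Delta}f_\ell}_{L^q(0,1;L^p)}\ge N_\ell^{d(\frac12-\frac1p)-\frac1q-\frac3\ell},\qquad\norm{e^{\im t\Delta}\tilde f_\ell}_{L^q(0,1;L^p)}\ge N_\ell^{\frac d2(\frac12-\frac1p)-\frac3\ell}.
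\]
\end{Prop}

We first describe $M$. Let $n:=d-1$, $\mathbf e:=(1,0,\dots,0)\in\R^n$ and $\Ball:=\{|x-\mathbf e|<\frac14\}$. We fix disjoint open balls $\Ball_\ell\subset\{|x-\mathbf e|<\frac18\}$, $\ell\ge10$.

\emph{The hyperbolic part.} We take the quotient of $\R^n\times(0,\infty)$, with metric $y^{-2}(\df x^2+\df y^2)$, by the dilation with factor $256$. The isometry $\iota(x,y):=(-x,y)/(|x|^2+y^2)$ descends to it. We keep the union of the \emph{core} $\{|x|<y\}$, the \emph{entrance} $\Ball\times(\frac18,2)$ and the \emph{exit} $\iota(\Ball\times(\frac18,2))$. On the exit, $\iota$ provides coordinates $(x',y')\in\Ball\times(\frac18,2)$. Entrance and exit are embedded and disjoint, and their ends $\{y<\frac12\}$ and $\{y'<\frac12\}$ lie outside the core.

\emph{The tube.} We join these ends by $\Ball\times(-10,10)$ with coordinates $(x,z)$. We identify $x=x'$, $z=-10-\log(2y')$ at the exit and $z=10+\log(2y)$ at the entrance. For $z\ne0$, the metric is $\df z^2+g_z$, where $g_z$ is a smooth family of metrics on $\Ball$ which matches the hyperbolic metric at both ends. We require $g_z=\df x^2$ for $4\le z\le6$ and $g_z=z^2\omega^*g_{S^n}$ for $0<|z|<3$, where
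\[
\omega(x):=\big(x-\mathbf e,\sqrt{1-|x-\mathbf e|^2}\big)\in S^n.
\]

\emph{The focus.} The map $X=z\omega(x)$ identifies the part $0<|z|<3$ with a Euclidean double cone. We remove the slice $z=0$ and glue in the Euclidean ball $\{|X|<2\}$.

\emph{The gate.} Let $\chi$ be smooth with $0\le\chi'\le1$, $\chi=0$ near $4$ and $\chi=1$ near $6$. On $4\le z\le6$, we replace the metric by
\[
(1+\chi'(z)G(x))^2\df z^2+\df x^2,\qquad G:=\sum_{\ell\ge10}G_\ell.
\]
The real functions $G_\ell\in C_c^\infty(\Ball_\ell)$ will satisfy $\norm{G_\ell}_{C^\ell}\le2^{-\ell}$, so the metric is smooth.

All quasimodes below are supported in one compact subset of this open manifold. We enclose it in a compact submanifold with smooth boundary. We let $M$ be the double of that submanifold, with a smooth metric which is unchanged near the compact subset. The construction with index $\ell$ will not involve $G_{\ell'}$ for $\ell'\ne\ell$.

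\begin{Notation}
We fix $\ell$ and set $r:=6\ell$. For a large integer $m$ and a large power $Q$ of $256$, let
\[
R:=Q^m,\qquad N:=R^\ell,\qquad D:=m(\ell-2),\qquad Y^2:=NQ^{-8r}.
\]
We write $\xi\preceq\eta$ if there is $C$, \emph{independent of $m$}, such that $|\xi|\le Q^C\eta$ for all large $m$ and all $Q\ge Q_0(m)$. A function is \emph{negligible} if its Schwartz seminorms are $O(Q^{-j})$ for every $j$; on a subset, we restrict the seminorms to that subset. All estimates are uniform in the index $\nu$ defined next. At the end we choose first $m$ and then $Q$, so that the finitely many factors $Q^C$ are small powers of $R$.
\end{Notation}

Let $\mathcal N$ be the set of integers $\nu=\sum_{i=0}^{D-1}\nu_iQ^i$ with digits $0\le\nu_i<Q/16$. Then $|\mathcal N|\succeq N/R^2$. We define $\kappa=\kappa_\nu>0$ by
\begin{equation}\label{Eigen}
\kappa^2:=N^2+2NR\nu+N\sum_{i+j\ge D}\nu_i\nu_jQ^{i+j-D}\in N\Z.
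\end{equation}
As $R^2=NQ^{-D}$, this differs from $(N+R\nu)^2$ by at most $D^2QN$. Hence
\begin{equation}\label{Close}
\kappa-N-R\nu\preceq1,\qquad\kappa/N-1\preceq R^{-1},
\end{equation}
and the $\kappa_\nu$ are distinct. Finally, we set
\[
h:=\frac{Y^2}{2\kappa},\quad L:=20+2\log(2Y),\quad\vartheta:=-\frac{3\pi n}4,\quad\Four_hA(x):=(2\pi h)^{-\frac n2}\int_{\R^n}e^{\im x\cdot\xi/h}A(\xi)\,\df\xi.
\]
We will see that one round trip maps an amplitude $A$ to $e^{\im(\kappa L+\vartheta+\kappa G)}\Four_hA$. The next lemma provides a single gate for which all these maps have approximate fixed points.

\begin{Lemma}\label{Amplitudes}
There are a real $G_\ell\in C_c^\infty(\Ball_\ell)$ and, for each $\nu\in\mathcal N$, a function $A=A_\nu\in C_c^\infty(\Ball_\ell)$ such that the following holds for every $k$.
\begin{enumerate}
\item[a)] $\norm{G_\ell}_{C^k}\preceq R^{-1}$, $\norm A_{C^k}\preceq1$ and $\norm A_2\succeq1$. Near $\operatorname{supp}A$, the function $G_\ell$ is locally affine with $\nabla G_\ell\preceq N^{-1}$.
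\item[b)] The function $A':=e^{-\im(\kappa L+\vartheta+\kappa G_\ell)}A$ satisfies $\norm{\Four_hA-A'}_{C^k}\preceq N^{-1}$.
\item[c)] There is a finite set $\mathcal X\subset\Ball_\ell$, independent of $Q$ and $\nu$, such that for $0\le y\le2Y$
\[
A^+(\cdot,y):=e^{\im y^2\Delta_x/4\kappa}A,\qquad A^-(\cdot,y):=e^{-\im y^2\Delta_x/4\kappa}\Four_hA
\]
are negligible outside the $Q^{-1}$-neighbourhood of $\mathcal X-(y/Y)^2\mathcal X$.
\end{enumerate}
\end{Lemma}

\begin{proof}
\emph{Step 1. The delays.} By \eqref{Eigen}, $\zeta:=\kappa^2/N^2-1$ is a quadratic polynomial in the digits, and each of its monomials is $O(R^{-1})$. Expanding $(1+\zeta)^{-1/2}$ to order $3\ell$, we get
\[
N/\kappa=1+\sum_{j=1}^J\pi_j(\nu)+O(N^{-3}).
\]
Here $J$ and the implied constant are independent of $Q$, and each $\pi_j\preceq R^{-1}$ depends on at most $r$ digits. We choose $L'$ with $|L'-L|\le2\pi/N$ and $NL'+\vartheta\in2\pi\Z$, and set $t_j:=2(L'-L)+2JL'\pi_j$. Then $t_j\preceq R^{-1}$ and
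\begin{equation}\label{Closing}
2J(\kappa L+\vartheta)+\kappa\sum_{j=1}^Jt_j(\nu)=2J(NL'+\vartheta)+O(LN^{-2}).
\end{equation}

Let $t_j$ depend only on the digits at the distinct positions $i_1,\dots,i_r$, and set
\[
\sigma_j:=2\pi R^{-1}(Q^{-i_1-1},\dots,Q^{-i_r-1})\in\R^r.
\]
By \eqref{Close} and $\nu_i<Q/16$, the $l$-th component of $\kappa\sigma_j$ lies within $\frac1{2Q}$ of $2\pi\nu_{i_l}/Q$ modulo $2\pi$. For different values of these digits, the cubes of half side $2/Q$ around $(2\pi\nu_{i_l}/Q)_l$ are $2/Q$-separated. So there is a real smooth function $\Phi_j$ on $(\R/2\pi\Z)^r$ which takes the corresponding value of $t_j$ on each cube, with $\norm{\Phi_j}_{C^k}\preceq R^{-1}$.

\emph{Step 2. Reading the digits.} Let $P:=3Q^3$, $\mathbf P:=(1,P,\dots,P^{r-1})$ and
\[
\Theta(\theta):=\prod_{l=1}^r\cos^{2Q^3}(\theta_l/2)=\sum_{|\mathbf k|_\infty\le Q^3}\Theta_{\mathbf k}e^{\im\mathbf k\cdot\theta}.
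\]
The coefficients are even in $\mathbf k$, nonnegative and have sum $1$. The integers $\mathbf k\cdot\mathbf P$ are distinct. We fix an even function $0\ne b\in C_c^\infty(\{|\xi|<\frac18\})$ on $\R^n$ and define
\[
\Psi_\theta(\xi):=\sum_{\mathbf k}\Theta_{\mathbf k}e^{-\im\mathbf k\cdot\theta}\,b\big(\xi-(\mathbf k\cdot\mathbf P)\mathbf e\big).
\]
Then $\norm{\Psi_\theta}_2\succeq1$ and
\[
\Four_1\Psi_\theta(\xi)=\Theta(\xi_1\mathbf P-\theta)\,\Four_1b(\xi),\qquad\Four_1^2\Psi_\theta=\Psi_{-\theta}.
\]
If some component of its argument has distance at least $\frac1{4Q}$ from $2\pi\Z$, then $\Theta$ and its derivatives are $O(e^{-cQ})$. With negligible error, we can therefore cut off $\Four_1\Psi_\theta$ smoothly to the set where $|\xi|\le Q$ and all components of $\xi_1\mathbf P-\theta$ are within $\frac1{2Q}$ of $2\pi\Z$.

For $j=1,\dots,J$, let $\psi_{2j-1}:=\Psi_{\kappa\sigma_j}$, and let $\psi_{2j}$ be this cut-off version of $\Four_1\psi_{2j-1}$. All indices are understood cyclically. We set $w_{2j}(\xi):=\Phi_j(\xi_1\mathbf P)$ and choose real smooth functions $w_{2j+1}$ with
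\[
w_{2j+1}(\xi)=-\mathbf k\cdot(\sigma_j+\sigma_{j+1})\qquad\text{if }|\xi_1-\mathbf k\cdot\mathbf P|\le\tfrac14,\ |\mathbf k|_\infty\le Q^3.
\]
The $w_j$ are independent of $\nu$, and we can arrange $\norm{w_j}_{C^k}\preceq R^{-1}$.

On $\operatorname{supp}\psi_j$ we have $\xi\preceq1$, so $\sqrt{N/\kappa}\,\xi-\xi\preceq R^{-1}$. Hence $w_j(\sqrt{N/\kappa}\,\xi)$ is locally constant near $\operatorname{supp}\psi_j$. For the index $2j$, its value is $t_j(\nu)$ by Step 1. For the index $2j+1$, the associated phase factor turns $\Psi_{-\kappa\sigma_j}$ into $\Psi_{\kappa\sigma_{j+1}}$. Up to negligible errors, we thus have
\begin{equation}\label{Cycle}
e^{\im\kappa w_{j+1}(\sqrt{N/\kappa}\,\xi)}\,\Four_1\psi_j(\xi)=\gamma_j\psi_{j+1}(\xi),\qquad j=1,\dots,2J,
\end{equation}
where $\gamma_{2j-1}:=e^{\im\kappa t_j(\nu)}$ and $\gamma_{2j}:=1$.

\emph{Step 3. The gate.} We fix a set $\mathcal X=\{x_1,\dots,x_{2J}\}$ of distinct points in $\Ball_\ell$, and real $\chi_j\in C_c^\infty(\Ball_\ell)$ with disjoint supports and $\chi_j=1$ near $x_j$. We define
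\begin{align*}
G_\ell(x)&:=\sum_{j=1}^{2J}\chi_j(x)\Big[w_j\Big(\frac{\sqrt{2N}}Y(x-x_j)\Big)-\frac2{Y^2}\big(x_{j-1}\cdot x+x_{j+1}\cdot(x-x_j)\big)\Big],\\
A_j(x)&:=h^{-\frac n4}e^{-\im x_{j+1}\cdot(x-x_j)/h}\,\psi_j\Big(\frac{x-x_j}{\sqrt h}\Big).
\end{align*}
A change of variables gives
\[
\Four_hA_j(x)=h^{-\frac n4}e^{\im x_j\cdot x/h}(\Four_1\psi_j)\Big(\frac{x-x_{j+1}}{\sqrt h}\Big).
\]
Up to negligible errors, $\psi_j$ and $\Four_1\psi_j$ are sums of translates or modulations, by $O(Q^{3r})$, of fixed Schwartz functions. Their free evolutions over bounded times are therefore negligible for $|\xi|\ge Q^{4r-1}$. We have $\sqrt h\le Q^{-4r}$ and $y^2/4\kappa=\frac h2(y/Y)^2$. By Galilean invariance, the evolutions of $A_j$ and $\Four_hA_j$ in c) are negligible at distance more than $Q^{-1}$ from $x_j-(y/Y)^2x_{j+1}$ and $x_{j+1}-(y/Y)^2x_j$, respectively.

Since $2\kappa/Y^2=1/h$, formula \eqref{Cycle} shows that $e^{\im\kappa G_\ell}\Four_hA_j-\gamma_jA_{j+1}$ is negligible. We set $c_1:=1$, $c_{j+1}:=e^{\im(\kappa L+\vartheta)}\gamma_jc_j$ and $A:=\sum_{j=1}^{2J}c_jA_j$. Then a) and c) hold by construction. By \eqref{Closing}, we have $c_{2J+1}-1\preceq N^{-2}$, which gives b).
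\end{proof}

We write $\mathfrak j(x)\,\df x$ for the volume form of $\omega^*g_{S^n}$ and define
\[
u^\pm(x,y):=y^{\frac n2\pm\im\kappa}A^\pm(x,y),\qquad H(X):=\Big(\frac\kappa{2\pi}\Big)^{\frac n2}\int e^{\im\kappa X\cdot\omega(x)}A'(x)\,\mathfrak j(x)^{\frac12}\,\df x.
\]

\begin{Lemma}\label{Quasimodes}
For each $\nu\in\mathcal N$ there is $u_\nu\in C^\infty(M)$ with
\[
\norm{u_\nu}_2+\norm{(\Delta+\kappa_\nu^2)u_\nu}_2\preceq1.
\]
On $\{|X|<1\}$, it is a unimodular multiple of $H$. On the subset $\mathcal Z:=\{|x|\le3,\ Y/4\le y\le Y/2\}$ of the core, it differs negligibly from $u^+$.
\end{Lemma}

\begin{proof}
We construct local functions which satisfy the estimate. We say that two of them \emph{match} if, on their overlap, their difference has $L^2$-norm $\preceq N^{-1}$ and its gradient has $L^2$-norm $\preceq1$. Gluing matching functions by a cut-off with bounded gradient and Laplacian preserves the estimate.

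\emph{Step 1. The hyperbolic part.} In the half space, $\Delta=(y\partial_y)^2-ny\partial_y+y^2\Delta_x$ and the volume form is $y^{-n-1}\df x\,\df y$. The definition of $A^\pm$ gives
\[
(\Delta+\kappa^2)u^\pm=y^{\frac n2\pm\im\kappa}\big((y\partial_y)^2-\tfrac{n^2}4\big)A^\pm.
\]
For $y\le2Y$, all derivatives of $A^\pm$ with respect to $\partial_x$ and $y\partial_y$ are $\preceq1$ in $L^2_x\cap L^\infty_x$. Since $\log Y\preceq1$, the functions $u^\pm$ satisfy the estimate on $\frac18<y\le2Y$. By Lemma \ref{Amplitudes} c), we may cut them off with negligible error, to $x\in\Ball_\ell$ for $y\le20$ and to $|x|\le10$ for all $y$. Their supports then project into the union of the entrance and the core.

Let $(x',y'):=Y^2\iota(x,y)$. On the quotient this is the map $\iota$, because $Y^2$ is a power of $256$. Put $(x'',y''):=Y^2y^{-2}(-x,y)$. The kernel of the Euclidean Schr\"odinger group gives the pseudoconformal identity
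\[
A^+(x,y)=e^{-\im\pi n/4}(Y/y)^ne^{\im\kappa|x|^2/y^2}A^-(x'',y'').
\]
We have $(x',y')=(x'',y'')/(1+|x|^2/y^2)$. For $Y\le y\le2Y$ and $|x|\le50$, we also have $|x|^2/y^2\preceq N^{-1}$, and hence
\[
(1+|x|^2/y^2)^{\im\kappa}e^{-\im\kappa|x|^2/y^2}-1\preceq N^{-1},
\]
with the same bound for the derivatives $\partial_x$ and $y\partial_y$. Therefore $u^+(x,y)$ matches
\[
e^{-\im\pi n/4}Y^{2\im\kappa}u^-(x',y')
\]
on $Y\le y\le2Y$. We glue them there by a cut-off in $y/Y$, using $u^+$ below and the second function above. We then sum over the dilation group. At most $O(\log Y)$ terms overlap, so the estimate persists on the quotient.

On the end of the entrance, the result matches $y^{n/2+\im\kappa}A(x)$. On the end of the exit, by Lemma \ref{Amplitudes} b), it matches
\begin{equation}\label{Exit}
e^{-\im\pi n/4}Y^{2\im\kappa}(y')^{\frac n2-\im\kappa}A'(x').
\end{equation}
Every nontrivial translate of $\mathcal Z$ under the group lies in $\{|x|\le\frac14,\ y\le Y/64\}$ or in $\{|x'|\le\frac14,\ y'\le Y/64\}$. Its contribution is negligible by Lemma \ref{Amplitudes} c). This proves the assertion about $\mathcal Z$.

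\emph{Step 2. The tube and the focus.} For the metric $\df z^2+g_z$ and $\phi:=(\det g_z)^{-1/4}\tilde A(x)$, we have
\[
(\Delta+\kappa^2)(e^{\im\kappa z}\phi)=e^{\im\kappa z}\Delta\phi.
\]
On $|z|\ge1$, this is $\preceq1$ for $\tilde A=A'$ and for $\tilde A=A$. We use these functions to continue \eqref{Exit} along the tube.

In the ball, $(\Delta+\kappa^2)H=0$. By stationary phase, $H$ matches
\[
e^{-\im\frac{\pi n}4\operatorname{sgn}z}\,e^{\im\kappa z}|z|^{-\frac n2}\,\mathfrak j(x)^{-\frac12}A'(x)
\]
on $1<|X|<\frac32$, where this function is extended by zero outside the cones. Indeed, the remainders involve only finitely many derivatives of $A'$. Since $(\det g_z)^{1/4}=|z|^{n/2}\mathfrak j^{1/2}$, passing the focus multiplies the amplitude by $e^{-\im\pi n/2}$.

\emph{Step 3. The gate.} Here we use $e^{\im\kappa(z+\chi(z)G(x))}A'(x)$. With $\varrho:=1+\chi'G$, we have
\[
\Delta=(\varrho^{-1}\partial_z)^2+\varrho^{-1}\nabla_x\cdot\varrho\nabla_x.
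\]
The first operator acts on our function as multiplication by $-\kappa^2$. The second gives a term $\preceq1$ by Lemma \ref{Amplitudes} a).

Collecting the phases, we arrive at the end of the entrance with
\[
e^{\im(\kappa L+\vartheta+\kappa G_\ell)}y^{\frac n2+\im\kappa}A'=y^{\frac n2+\im\kappa}A.
\]
This matches the function from Step 1, and the construction closes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Lower}]
\emph{Step 1.} For $\sum_\nu|c_\nu|^2=1$, let $v(t):=\sum_\nu c_\nu e^{-\im\kappa_\nu^2t}u_\nu$. By \eqref{Eigen}, $v$ has period $2\pi/N$. By Parseval's identity in time and Lemma \ref{Quasimodes}, the means of $\norm v_2^2$ and $\norm{(\im\partial_t+\Delta)v}_2^2$ over a period are $\preceq1$. Duhamel's formula gives
\begin{equation}\label{Approx}
\norm{e^{\im t\Delta}v(0)-v(t)}_2\preceq R^{-2},\qquad0\le t\le R^{-2}.
\end{equation}
Averaging over a period, we infer $\norm{v(0)}_2\preceq1$. Applying this bound to the coefficients $\kappa_\nu^2c_\nu$, we also get $\norm{\Delta v(0)}_2\preceq N^2$. Hence $\norm{\nabla v(0)}_2\preceq N$.

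\emph{Step 2.} The restriction of $H$ to the hyperplane $X=(X',0)$ is a rescaled Fourier transform. By Plancherel's theorem,
\[
\int|H(X',0)|^2\df X'\succeq1,\qquad\int|NX'|^2|H(X',0)|^2\df X'\preceq1.
\]
So half of the first integral comes from a ball $|X'|\le Q^C/N$. Summing over $\nu$, we find a point $X_0$ in this ball with $\sum_\nu|u_\nu(X_0)|^2\succeq|\mathcal N|N^n$. We take $c_\nu$ proportional to $\overline{u_\nu(X_0)}$. On $|X|<1$, we have
\[
N^{-1}|\nabla v|+N^{-2}|\partial_tv|\preceq|\mathcal N|^{\frac12}N^{\frac n2}\preceq|v(0,X_0)|.
\]
Hence $|v|\succeq N^{d/2}/R$ if $|X-X_0|\le Q^{-C}N^{-1}$ and $\operatorname{dist}(t,\frac{2\pi}N\Z)\le Q^{-C}N^{-2}$, for a suitable $C$. Thus, for a set of times in $[0,R^{-2}]$ of measure $\succeq R^{-2}N^{-1}$, the function $v(t)$ has $L^2$-norm $\succeq R^{-1}$ on a set of volume $\preceq N^{-d}$.

\emph{Step 3.} For a second choice of coefficients, we use only $\mathcal N':=\{\nu\in\mathcal N:R\nu\le\sqrt N\}$. We have $|\mathcal N'|\succeq\sqrt N/R$. Let $y_0:=Y/3$. By Lemma \ref{Amplitudes}, there is $|x_0|\le2$ with $\sum_{\mathcal N'}|A_\nu^+(x_0,y_0)|^2\succeq|\mathcal N'|$. We take $c_\nu$ proportional to $\overline{u_\nu^+(x_0,y_0)}$. With $z:=\log(y/y_0)$, the phases in $v$ are
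\[
\kappa z-\kappa^2t=(Nz-N^2t)+(\kappa-N)(z-2Nt)-(\kappa-N)^2t,
\]
and $\kappa-N\preceq\sqrt N$. For a suitable $C$, it follows that $|v|\succeq y^{n/2}|\mathcal N'|^{1/2}$ whenever
\[
|t|\le Q^{-C}N^{-1},\qquad|z-2Nt|\le Q^{-C}N^{-\frac12},\qquad|x-x_0|\le Q^{-C}.
\]
The volume form is $y^{-n}\df x\,\df z$, and $v$ is periodic. Thus, for a set of times in $[0,R^{-2}]$ of measure $\succeq R^{-2}$, the function $v(t)$ has $L^2$-norm $\succeq R^{-1}$ on a set of volume $\preceq N^{-d/2}$.

\emph{Step 4.} By \eqref{Approx}, the conclusions of Steps 2 and 3 also hold for $e^{\im t\Delta}v(0)$. We normalize $v(0)$ using Step 1 and apply H\"older's inequality on the small sets. This gives the two asserted bounds with $Q^{-C}R^{-2}$ in place of $N^{-3/\ell}=R^{-3}$, where $C$ is independent of $p,q,m$. We choose $m$ and then $Q$ so large that $Q^C\le R$ and $\norm{G_\ell}_{C^\ell}\le2^{-\ell}$, and set $N_\ell:=N$.
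\end{proof}

\section{Instability}

The positive part of Theorem \ref{Sharp} is contained in Theorem \ref{Uniqueness}. For the converse, we set
\[
p:=\alpha+1,\qquad\gamma:=\max\Big\{\frac{da}4,\frac{da}2-1\Big\}.
\]
Subcriticality gives $\gamma<p$, and the excluded pairs $(d,\alpha)$ are exactly those with $\gamma>a$. We fix such a pair and a number $s\in(\gamma/p,1)$. We take $M$ from Proposition \ref{Lower} and \emph{assume that \eqref{NLS} is stable on $M$}, with constants $R,T_0,K$.

The functional $\mathcal E(u):=\frac12\norm u_{H^1}^2+\frac\lambda p\norm u_p^p$ is uniformly convex near $0\in H^1$. For small $\norm{u_0}_{H^1}$, the Galerkin method yields a global $H^1$-solution with conserved mass, $\mathcal E(u(t))\le\mathcal E(u_0)$ and $\norm{u(t)}_{H^1}\le2\norm{u_0}_{H^1}$. We only use these solutions. They propagate regularity through the time derivative, as in \cite{Kato}.

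\begin{Lemma}\label{Htwo}
If $u_0\in H^2$ is small in $H^1$, then $\norm{u(t)}_{H^2}\lesssim\norm{u_0}_{H^2}$ for $t\in[0,T_0]$.
\end{Lemma}

\begin{proof}
The embedding $H^{1+1/\alpha}\hookrightarrow L^{2\alpha}$ gives $\norm{F(\phi)}_2\lesssim\norm\phi_{H^1}^a\norm\phi_{H^2}$. Let $z:=u-u_0$. Convexity and the energy inequality imply
\[
\norm z_{H^1}^2\lesssim|\mathcal E'(u_0)z|\lesssim\norm{u_0}_{H^2}\norm z_2.
\]
From the equation $\im\partial_tz+\Delta z=\lambda(F(u)-F(u_0))+\lambda F(u_0)-\Delta u_0$, we get
\[
\frac{\df}{\df t}\norm z_2^2\lesssim\norm z_{H^1}^2+\norm{u_0}_{H^2}\norm z_2\lesssim\norm{u_0}_{H^2}\norm z_2.
\]
Hence $\norm{z(t)}_2\lesssim t\norm{u_0}_{H^2}$. Stability, applied to $u$ and its time translates, gives $\norm{\partial_tu}_{L^\infty(0,T_0;L^2)}\lesssim\norm{u_0}_{H^2}$. For almost every $t$, \eqref{NLS} is thus a subcritical elliptic equation with right hand side in $L^2$, so $u(t)\in H^2$. The term $F(u)$ can be absorbed by smallness, and weak continuity extends the bound to all $t$.
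\end{proof}

We know little about the waves on $M$ other than the quasimodes. We therefore pass to a scale at which the Strichartz constant is almost homogeneous. For real $N\ge1$ and $T>0$, let
\[
S(N,T):=\sup\Big\{\int_0^T\norm{e^{\im t\Delta}f}_p^p\,\df t:\ \norm f_2^2+N^{-2}\norm{\nabla f}_2^2\le1\Big\},\qquad\mathfrak s(N,T):=\frac{S(N,T)}{N^\gamma T}.
\]
For $f$ with frequencies $O(N)$, Lemma \ref{Strichartz} gives $\int_0^{1/N}\norm{e^{\im t\Delta}f}_p^p\,\df t\lesssim N^{\gamma-1}\norm f_2^p$. Here we use H\"older's inequality in time if $a\le4/d$, and Lemma \ref{Bernstein} otherwise. Summing over time intervals and dyadic frequencies, and using $\gamma<p$, we obtain $\mathfrak s(N,T)\le C$ for $NT\ge1$. On the other hand, Proposition \ref{Lower} with $q=p$ and subadditivity in $T$ give $\mathfrak s(N_\ell,T_0)\gtrsim N_\ell^{-3p/\ell}$.

Let $\delta>0$ be small. We take $\ell$ large, depending on $\delta$, so that in particular $N_\ell\ge e^{1/\delta}$ and $\mathfrak s(N_\ell,T_0)\ge N_\ell^{-\delta^2}$. The continuous function $\mathfrak s(N,T)(T/N)^\delta$ attains its maximum on $\{N\ge N_\ell,\ 1/N\le T\le T_0\}$. From now on, $(N,T)$ is a maximum point and $S:=S(N,T)$. Comparison with $(N_\ell,T_0)$ gives $\mathfrak s(N,T)\ge N_\ell^{-\delta^2}$ and $T\ge C^{-1/\delta}T_0N_\ell^{-\delta}$. For $\ell$ large, we therefore have
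\begin{equation}\label{Size}
S\ge N^{\gamma-\delta}T,\qquad T\ge N^{-2\delta}.
\end{equation}
Maximality also gives
\begin{equation}\label{Homog}
S(mN,\tau T)\le m^{\gamma+\delta}\tau^{1-\delta}S\qquad\text{if }m\ge1\ge\tau\text{ and }m\tau NT\ge1.
\end{equation}

\begin{Notation}
Constants are independent of $\delta$, and $o(1)$ refers to $\delta\to0$. We set $\Lambda:=1-N^{-2}\Delta$ and
\[
[f]_\sigma:=\norm{\Lambda^{\sigma/2}f}_2,\qquad\norm z_{X(I)}:=S^{-\frac1p}\norm z_{L^p(I\times M)},\qquad\norm z_{X'(I)}:=S^{-\frac1{p'}}\norm z_{L^{p'}(I\times M)}.
\]
We write $f=\sum_{m=1,2,4,\dots}f_m$ for a smooth decomposition into frequencies of size $mN$, where $f_1$ contains all lower frequencies.
\end{Notation}

Let $|I|\le\tau T$ with $\delta\le\tau\le1$. Then \eqref{Homog}, summation over $m$ and duality give
\begin{equation}\label{Dual}
\norm{e^{\im t\Delta}f}_{X(I)}\lesssim\tau^{\frac1p}[f]_s,\qquad\Big[\frac1S\int_Ie^{-\im t\Delta}g\,\df t\Big]_{-s}\lesssim\tau^{\frac1p}\norm g_{X'(I)}.
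\end{equation}

\begin{Lemma}\label{Inhom}
If $|I|\le\tau T$, $\delta\le\tau\le1$ and $\im\partial_tz+\Delta z=g/S+\tilde g/T$ on $I$, then
\[
\norm z_{X(I)}\lesssim\tau^{\frac1p}\sup_I[z]_s+o(1)\Big(\norm g_{X'(I)}+\sup_I\norm{\tilde g}_2+\sup_I[z]_2\Big).
\]
\end{Lemma}

\begin{proof}
Let first $m\le m_*:=N^{1/(p-1)}$. We set $\tau_m:=\delta m^{-ps}$ and $\epsilon_m^p:=m^{\gamma+\delta}\tau_m^{1-\delta}$. For small $\delta$, we have $m\tau_mNT\ge1$ because $s<1$, and $\sum_m\epsilon_m=o(1)$ because $ps>\gamma$. We split $I$ into at most $2\tau/\tau_m$ intervals $I'$ of length at most $\tau_mT$. By \eqref{Homog}, its dual and the Christ-Kiselev lemma,
\[
\norm{z_m}_{X(I')}\lesssim\epsilon_m\big(\sup\norm{z_m}_2+\tau_m\sup\norm{\tilde g}_2\big)+\epsilon_m^2\norm g_{X'(I')}.
\]
We take the $\ell^p$-norm over the intervals and use $\ell^{p'}\subset\ell^p$. For fixed $s'\in(\gamma/p,s)$ and small $\delta$, this gives
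\[
\norm{z_m}_{X(I)}\lesssim\tau^{\frac1p}m^{s'}\big(\sup\norm{z_m}_2+\tau_m\sup\norm{\tilde g}_2\big)+\epsilon_m^2\norm g_{X'(I)},
\]
which sums to the asserted bound. For $m>m_*$, Lemma \ref{Bernstein}, \eqref{Size} and $\frac{da}2\le\gamma+1$ yield
\[
\norm{z_m}_{X(I)}^p\lesssim N^{1+\delta}m^{\gamma+1-2p}\sup[z]_2^p.
\]
These terms sum to $o(1)\sup[z]_2$, since $2p-\gamma-1>p-1$.
\end{proof}

Since $H^1\hookrightarrow L^p$ is compact, the supremum $S$ is attained at some $\phi$ with $[\phi]_1=1$. Let $v(t):=e^{\im t\Delta}\phi$ and
\[
\mathcal D(t):=\frac1S\int_0^te^{-\im t'\Delta}F(v(t'))\,\df t'-\frac tT\Lambda\phi.
\]
The Euler-Lagrange equation reads $\mathcal D(T)=0$. By our choice of scale, it almost holds on subintervals as well.

\begin{Lemma}\label{Maximizer}
We have $\sup_{0\le t\le T}[\mathcal D(t)]_{-1}=o(1)$, $[\phi]_2\lesssim1$ and $\norm\phi_2\gtrsim1$.
\end{Lemma}

\begin{proof}
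By \eqref{Homog} and monotonicity, $S(N,\tau T)/S\le\tau+o(1)$ uniformly in $\tau\in[0,1]$. Let $\psi:=\mathcal D(\tau T)+\tau\Lambda\phi$. H\"older's inequality gives $[\psi]_{-1}\le\tau+o(1)$. Moreover,
\[
(\psi,\phi)_{L^2}=1-\norm v_{X([\tau T,T])}^p\ge\tau-o(1).
\]
Expanding $[\psi-\tau\Lambda\phi]_{-1}^2$ proves the first assertion.

For $m\ge2$, we split $F(v)$ into $F(v)-F(v_{\le m})$ and $F(v_{\le m})$. We apply the last estimate of Lemma \ref{Bernstein} and the chain rule to the second part. With $\mathcal D(T)=0$, \eqref{Dual} and $\norm v_{X([0,T])}=1$, we obtain
\[
m^2\norm{\phi_m}_2\lesssim m^s\norm{F(v)_m}_{X'([0,T])}\lesssim m^s\sum_{m'}\min\Big\{1,\frac{m'}m\Big\}(m')^s\norm{\phi_{m'}}_2.
\]
So a bound $\norm{\phi_m}_2\lesssim m^{-\sigma}$ with $1\le\sigma<1+s$ improves to the exponent $\sigma+2(1-s)$. Starting from $\sigma=1$, we reach any exponent below $3-s$ in finitely many steps. Hence $[\phi]_2\lesssim1$. Finally, $1=[\phi]_1^2\le\norm\phi_2[\phi]_2$.
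\end{proof}

Fix $b\in\R$ with $\lambda b>0$, and let $\varrho_b:=(|b|/S)^{1/a}$. By \eqref{Size} and $\gamma>a$, we have $\varrho_bN=o(1)$. Hence $\varrho_b\psi$ is small in $H^1$ whenever $[\psi]_1=1$. If $u$ is the solution of \eqref{NLS} with this initial value, then $U:=u/\varrho_b$ solves
\begin{equation}\label{Rescaled}
\im\partial_tU+\Delta U=bF(U)/S.
\end{equation}

\begin{Prop}\label{Rotation}
Let $U^b$ be the solution of \eqref{Rescaled} with $U^b(0)=\phi$, and let $\Phi^b(t):=e^{-\im bt\Lambda/T}v(t)$. Then
\[
\sup_{0\le t\le T/2}\norm{U^b(t)-\Phi^b(t)}_2=o(1).
\]
\end{Prop}

\begin{proof}
Constants may depend on $b$, and we write $\Phi=\Phi^b$.

\emph{Step 1.} We have $\im\partial_t\Phi+\Delta\Phi=b\Lambda\Phi/T$, and $\Phi(t)=e^{-\im bt/T}v(ct)$ with $c:=1+b/(TN^2)=1+o(1)$. Therefore
\begin{equation}\label{Defect}
\int_0^te^{-\im t'\Delta}\Big(\frac{F(\Phi)}S-\frac{\Lambda\Phi}T\Big)\df t'=\int_0^te^{-\im bt'\Lambda/T}\mathcal D'(ct')\,\df t'.
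\end{equation}
An integration by parts and Lemma \ref{Maximizer} show that this is $o(1)$ in the norm $[\cdot]_{-3}$, uniformly for $t\le T/2$.

\emph{Step 2.} We fix a small $\tau>0$; implied constants will not depend on it. Let $I=[t_0,t_1]\subset[0,T/2]$ have length at most $\tau T$. Let $U$ solve \eqref{Rescaled} with $U(t_0)=\Phi(t_0)$, and put $w:=U-\Phi$. Lemmas \ref{Htwo} and \ref{Maximizer} and conservation of mass give $[U]_2+[\Phi]_2\lesssim1$ on $I$.

By Lemma \ref{Inhom}, $\norm U_{X([t_0,t])}\le C+o(1)\norm U_{X([t_0,t])}^\alpha$. Continuity in $t$ yields $\norm U_{X(I)}\lesssim1$. Applying the lemma to $U$, $\Phi$ and $w$, we get
\[
\norm U_{X(I)}+\norm\Phi_{X(I)}\lesssim\tau^{\frac1p}+o(1),\qquad\norm w_{X(I)}\lesssim\tau^{\frac1p}\sup_I[w]_s+o(1).
\]
We write $w=w'+w''$, where $w'$ is the Duhamel integral of $b(F(U)-F(\Phi))/S$. By \eqref{Dual}, H\"older's inequality and \eqref{Defect},
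\[
[w']_{-s}\lesssim\tau\sup_I[w]_s+o(1),\qquad[w'']_{-3}=o(1).
\]
We use these bounds on the spectral subspace $\{\Lambda\le m^2\}$, and $[w]_2\lesssim1$ on its complement. For fixed $m\ge1$, this gives
\begin{align*}
[w]_s&\le C\tau m^{2s}\sup_I[w]_s+Cm^{s-2}+o(1),\\
\norm w_2&\le C\tau m^s\sup_I[w]_s+Cm^{-2}+o(1).
\end{align*}
We choose $m$ with $C\tau m^{2s}=\frac12$. Then $\sup_I[w]_s\lesssim m^{s-2}+o(1)$, and so
\begin{equation}\label{Local}
\sup_I\norm w_2\lesssim m^{-2}+o(1)\lesssim\tau^{1/s}+o(1).
\end{equation}

\emph{Step 3.} We conclude by the classical telescoping argument for a Lipschitz flow; see \cite{LZ} for a recent use of a continuous version. Let $U_j$ be the solution starting from $\Phi(j\tau T)$ at time $j\tau T$. At time $(j+1)\tau T$, the difference $U_j-U_{j+1}$ is bounded by \eqref{Local}. By stability, it later grows at most by the factor $K$. Summing at most $1/\tau$ terms, we obtain
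\[
\limsup_{\delta\to0}\sup_{t\le T/2}\norm{U^b(t)-\Phi(t)}_2\lesssim\tau^{\frac1s-1}.
\]
Since $s<1$, the assertion follows as $\tau\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Sharp}]
Let $b_0>0$, $b:=\lambda b_0$ and $b':=\lambda(b_0+4)$. Stability for $\varrho_bU^b$ and $\varrho_{b'}U^{b'}$, together with conservation of mass, gives
\[
\norm{U^b(t)-U^{b'}(t)}_2\le(K+1)\big((1+4/b_0)^{1/a}-1\big)\norm\phi_2\le\tfrac12\norm\phi_2,\qquad t\le T,
\]
once $b_0$ is fixed large enough. On the other hand, $\Lambda\ge1$ implies
\[
\frac2T\int_0^{T/2}\norm{\Phi^b(t)-\Phi^{b'}(t)}_2^2\,\df t=2\norm\phi_2^2-\Big(\frac{\sin2\Lambda}\Lambda\phi,\phi\Big)_{L^2}\ge\norm\phi_2^2.
\]
Since $\norm\phi_2\gtrsim1$, this contradicts Proposition \ref{Rotation} for small $\delta$. Hence \eqref{NLS} is not stable on $M$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BSS} M. Blair, H. Smith, C. Sogge, \emph{On Strichartz estimates for Schr\"odinger operators in compact manifolds with boundary}, Proc. Amer. Math. Soc. 136 (2008).
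\bibitem{Brz} Z. Brze\'zniak, \emph{On stochastic convolution in Banach spaces and applications}, Stochastics Stochastics Rep. 61 (1997).
\bibitem{BHWex} Z. Brze\'zniak, F. Hornung, L. Weis, \emph{Martingale solutions for the stochastic nonlinear Schr\"odinger equation in the energy space}, arXiv:1707.05610.
\bibitem{BHW} Z. Brze\'zniak, F. Hornung, L. Weis, \emph{Uniqueness of martingale solutions for the stochastic nonlinear Schr\"odinger equation on 3d compact manifolds}, arXiv:1808.10619.
\bibitem{BM} Z. Brze\'zniak, A. Millet, \emph{On the stochastic Strichartz estimates and the stochastic nonlinear Schr\"odinger equation on a compact riemannian manifold}, arXiv:1209.3578.
\bibitem{BGTinst} N. Burq, P. G\'erard, N. Tzvetkov, \emph{An instability property of the nonlinear Schr\"odinger equation on $S^d$}, Math. Res. Lett. 9 (2002).
\bibitem{BGT} N. Burq, P. G\'erard, N. Tzvetkov, \emph{Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. 126 (2004).
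\bibitem{BGT3} N. Burq, P. G\'erard, N. Tzvetkov, \emph{Multilinear eigenfunction estimates and global existence for the three dimensional nonlinear Schr\"odinger equations}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).
\bibitem{CM} K. Cheung, R. Mosincat, \emph{Stochastic nonlinear Schr\"odinger equations on tori}, Stoch. Partial Differ. Equ. Anal. Comput. 7 (2019).
\bibitem{CK} M. Christ, A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001).
\bibitem{GP} P. G\'erard, V. Pierfelice, \emph{Nonlinear Schr\"odinger equation on four-dimensional compact manifolds}, arXiv:math/0508116.
\bibitem{GTS} S. Gonchenko, D. Turaev, L. Shilnikov, \emph{Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps}, Nonlinearity 20 (2007).
\bibitem{HS} X. Huang, C. Sogge, \emph{Strichartz estimates for the Schr\"odinger equation on compact manifolds with nonpositive sectional curvature}, arXiv:2407.13026.
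\bibitem{HSZoll} X. Huang, C. Sogge, \emph{Strichartz estimates for the Schr\"odinger equation on Zoll manifolds}, arXiv:2505.00884.
\bibitem{Kato} T. Kato, \emph{On nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 46 (1987).
\bibitem{Kitaev} A. Kitaev, \emph{Quantum measurements and the Abelian stabilizer problem}, arXiv:quant-ph/9511026.
\bibitem{Kunze} M. Kunze, \emph{On a class of martingale problems on Banach spaces}, Electron. J. Probab. 18 (2013).
\bibitem{KK} B. Kwak, S. Kwon, \emph{Critical local well-posedness of the nonlinear Schr\"odinger equation on the torus}, arXiv:2411.17147.
\bibitem{LZ} Y. Luo, J. Zheng, \emph{Unconditional uniqueness for the cubic nonlinear Schr\"odinger equation in $H^{1/2}(\mathbb T^3)$}, arXiv:2610.34733.
\bibitem{PTV} F. Planchon, N. Tzvetkov, N. Visciglia, \emph{On the growth of Sobolev norms for NLS on 2- and 3-dimensional manifolds}, Anal. PDE 10 (2017).
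\bibitem{Ralston} J. Ralston, \emph{On the construction of quasimodes associated with stable periodic orbits}, Comm. Math. Phys. 51 (1976).
\end{thebibliography}

\end{document}
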